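\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\ncRCD}{\mathsf{ncRCD}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\tB}{\widetilde B}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\td}{\tilde d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

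\title{\large\bfseries SINGULAR SETS OF LIMITS OF MANIFOLDS\\ WITH CRITICAL INTEGRAL RICCI CURVATURE BOUNDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
The Cheeger--Colding theory of noncollapsed limits is known to survive when the negative part of the Ricci curvature is controlled in $L^p$ with $p>n/2$, or in a Kato class. At the scale-invariant exponent $p=n/2$, the error in the Bishop--Gromov inequality is no longer summable over scales, even if the Sobolev constant is bounded.

We develop a structure theory at this endpoint. Following an idea of Bellati and Wang from free boundary problems, we work with a truncated monotone quantity that is allowed to diverge slowly. Ours is a volume ratio in an auxiliary conformal metric. It shows that at most $CJ^{1-2/n}$ of the first $J$ dyadic scales at a point are far from conical, and this rate is optimal. Where the $L^{n/2}$ norm is small, we deduce a $Cr^{n-k-\eta}$ bound for the volume of the $r$-neighborhood of the $k$-th quantitative stratum.

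For limits of closed manifolds with bounded volume, Sobolev constant and $\|\Ric_-\|_{L^{n/2}}$, with no smallness assumed, we prove that the singular set has Hausdorff dimension at most $n-2$. Away from finitely many points, volume converges to $\cH^n$ and every tangent cone is a noncollapsed $\RCD(0,n)$ space. Tangent cones can fail to be metric cones, but only on a set of Hausdorff dimension zero.
\end{abstract}

\tableofcontents
\setlength{\parskip}{0.4em}

\section{Introduction}

Let $(M,g)$ be a Riemannian manifold of dimension $n\geq3$, and let $\Ric_-\geq 0$ be the negative part of the lowest eigenvalue of its Ricci tensor. We ask what a noncollapsed Gromov--Hausdorff limit of such manifolds looks like when $\Ric_-$ is bounded only in the norm that does not change under rescaling,
\begin{equation}\label{eq:crit}
\|\Ric_-\|_{L^{n/2}}=\Big(\int \Ric_-^{\,n/2}\,d\vol\Big)^{2/n}.
\end{equation}

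For a pointwise bound on $\Ric_-$, the answer is given by the work of Colding and Cheeger--Colding \cite{Col97,CC96,CC97}. Volume converges, tangent cones are metric cones, and the singular set has codimension at least two. Cheeger--Naber \cite{CN13} made the dimension bounds quantitative, and Cheeger--Jiang--Naber \cite{CJN21} made these estimates sharp. All of this rests on the volume ratio being monotone and bounded.

Petersen--Wei \cite{PW97,PW01} extended volume comparison, and parts of this theory, to $L^p$ bounds with $p>n/2$; see also \cite{TZ16,Ket21}. Carron--Mondello--Tewodrose \cite{CMT24,CMT23} went further and treated Kato bounds. In both settings, the scale-invariant size of $\Ric_-$ at a point is summable over dyadic scales. Under \eqref{eq:crit}, only its $\frac n2$-th power is summable, so neither theory applies.

By itself, a bound on \eqref{eq:crit} says very little about the geometry \cite{Gal88,Aub07}, and the natural way to exclude collapse is to bound the Sobolev constant as well. Under these two hypotheses Carron \cite{Car20} proved Euclidean volume growth. Within a fixed conformal class, Aldana--Carron--Tapie \cite{ACT21} obtained compactness from $L^{n/2}$ curvature bounds by means of $A_\infty$ weights. We know of no result on volume convergence, tangent cones or singular strata for general limits at this exponent. These are the questions answered here.

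Our starting point is the recent work of Bellati--Wang \cite{BW26} on the one-phase free boundary problem in Ricci limit spaces, where a bounded monotone quantity is also missing. They truncate their quantity at a lower scale and show by Cauchy--Schwarz that it grows like $\sqrt J$ over $J$ scales. They then observe that the covering argument of \cite{CN13} tolerates such growth. We apply this idea to the space itself, with H\"older's inequality in place of Cauchy--Schwarz. In \cite{BW26} the ambient compactness theory is already available. Here it has to be built, and that takes up most of the paper.

Our results are local, and are stated for the following class.

\begin{definition}
Let $\eps_n>0$ be the dimensional constant fixed in Section~\ref{sec:construction}. For $A>0$, we write $(M,g,p)\in\cM(n,A)$ if $M$ is a connected $n$-manifold without boundary, $B_4(p)$ is relatively compact, and
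\begin{equation}\label{eq:class}
\|\psi\|_{L^{2n/(n-2)}}^2\leq A\int|\nabla\psi|^2\,d\vol\quad\text{for }\psi\in C_c^\infty(B_4(p)),
\qquad A\|\Ric_-\|_{L^{n/2}(B_4(p))}\leq\eps_n .
\end{equation}
\end{definition}

The smallness in \eqref{eq:class} is removed in Corollary~\ref{cor:global}, at the price of finitely many points.

\subsection{Quantitative Singular Strata}

We use the stratification of \cite{CN13}. Below, $r_0=r_0(n,A)\in(0,\frac18)$ is the radius fixed in Section~\ref{sec:volumeformula}, and $C(Z)$ is the metric cone over a compact space $Z$. We allow $C(Z)$ to be a point.

\begin{definition}
A ball $B_r(x)$ is \emph{$(k,\eps)$-symmetric} if it is $\eps r$-close, in the pointed Gromov--Hausdorff sense, to the $r$-ball about the vertex of some $\R^k\times C(Z)$. For $0<r\leq r_0$ we set
\[
\cS^k_{\eps,r}:=\{x\in B_{3/2}(p): B_t(x)\text{ is not $(k+1,\eps)$-symmetric for any }t\in[r,r_0]\}.
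\]
In a limit space, $\cS^k$ is the set of points at which no tangent cone splits off $\R^{k+1}$. The \emph{singular set} $\cS$ is the set of points having a tangent cone different from $\R^n$.
\end{definition}

\subsection{Truncated Volume Quantity}

The Riccati inequality for $g$ cannot be closed at $p=n/2$, so we change the metric. On a domain $\Omega$ with $B_3(p)\subset\Omega\Subset B_4(p)$, we construct a function $w$ such that
\[
\tilde g=e^{2w}g,\qquad m=e^{2w}\vol
\]
has nonnegative Bakry--\'Emery Ricci curvature in dimension $n+\frac12$. This is a time change in the sense of \cite{Stu18,HS22}, and its use for absorbing a potential is due to \cite{CMT23}. Under a Kato bound $w$ is bounded, and the two metrics are bi-Lipschitz. For us $w$ has no uniform bound, and the metrics are comparable only one scale at a time.

Write $\tB_s(x)$ for the balls of $\tilde g$. For $s$ below a radius $\bar s(x)$ defined in Section~\ref{sec:construction}, we consider the normalized volume ratio
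\begin{equation}\label{eq:theta}
\theta(x,s):=\exp\Big((n-2)\inf_{\tB_s(x)}w\Big)\,\frac{m(\tB_s(x))}{s^n}.
\end{equation}
Its failure to be monotone is controlled by a function $e(x,s)\geq0$, defined in \eqref{eq:e}, which measures $\nabla w$ and $\Ric_-$ at the scales near $s$.

\begin{theorem}[Truncated Volume Quantity]\label{thm:mono}
Let $(M,g,p)\in\cM(n,A)$. There are constants $C_*,C$, depending only on $n$ and $A$, with the following property. For $x\in\Omega$ and $0<s_0\leq s\leq\bar s(x)$, define
\[
\cW_{s_0,s}(x):=-\log\theta(x,s)+C_*\int_{s_0}^s e(x,t)\,\frac{dt}{t}.
\]
Then $C^{-1}\leq\theta\leq C$ and $\int_0^{\bar s(x)}e(x,t)^{n/2}\,\frac{dt}t\leq C$. Moreover, for $s\leq s'\leq\bar s(x)$,
\begin{align}
\cW_{s_0,s'}(x)-\cW_{s_0,s}(x)&\geq\int_s^{s'}e(x,t)\,\frac{dt}t,\label{eq:mono}\\
|\cW_{s_0,s}(x)|&\leq C\Big(1+\Big|\log\frac s{s_0}\Big|^{1-2/n}\Big).\label{eq:Wbound}
\end{align}
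\end{theorem}

The bound \eqref{eq:Wbound} blows up as $s_0\to0$, but sublinearly in the number of scales. When $n=4$, the rate is the square root found in \cite{BW26}.

\subsection{Main Results}

Put $k_*:=\min\{k,n-2\}$, and let $T_r(\cdot)$ denote the $r$-neighborhood.

\begin{theorem}\label{thm:main}
Let $(M,g,p)\in\cM(n,A)$, let $\eps,\eta\in(0,1)$, and let $0\leq k\leq n-1$.
\begin{enumerate}
\item For $x\in B_2(p)$ and $r\leq 2r_0$, we have $C^{-1}r^n\leq\vol B_r(x)\leq Cr^n$, with $C=C(n,A)$.
\item For $x\in B_2(p)$ and $J\geq1$, at most $C(n,A,\eps)J^{1-2/n}$ of the balls $B_{2^{-j}r_0}(x)$, $1\leq j\leq J$, fail to be $(0,\eps)$-symmetric.
\item For $r\leq r_0$, we have $\vol\big(T_r(\cS^k_{\eps,r})\cap B_1(p)\big)\leq C(n,A,\eps,\eta)\,r^{n-k_*-\eta}$.
\end{enumerate}
\end{theorem}

Item 1 is a local and uniform version of the volume growth in \cite{Car20}. It implies that the closed balls $\overline{B}_{3/2}(p)$, with their volume measures, form a precompact family.

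\begin{theorem}\label{thm:limit}
Let $(X,d,\mm,p)$ be a measured Gromov--Hausdorff limit of balls $\overline{B}_{3/2}(p_i)$ with $(M_i,g_i,p_i)\in\cM(n,A)$. The following hold in $B_1(p)$.
\begin{enumerate}
\item $\mm=\cH^n$.
\item Every tangent cone is a noncollapsed $\RCD(0,n)$ space. At each point, at least one tangent cone is a metric cone.
\item Outside a set of Hausdorff dimension zero, all tangent cones at a point are metric cones and have the same volume density.
\item $\dim_{\cH}\cS^k\leq k_*$ and $\dim_{\cH}\cS\leq n-2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:global}
Let $(M_i,g_i)$ be closed connected $n$-manifolds such that, for all $\psi\in C^\infty(M_i)$,
\[
\|\psi\|^2_{L^{2n/(n-2)}}\leq A\int(|\nabla\psi|^2+\psi^2)\,d\vol,\qquad \int_{M_i}\big(1+\Ric_-^{\,n/2}\big)\,d\vol\leq\Lambda .
\]
Then a subsequence converges to a compact metric measure space $X$. The conclusions of Theorem~\ref{thm:limit} hold on $X$ minus at most $C(n,A)\Lambda$ points. In particular, $\dim_\cH\cS\leq n-2$.
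\end{corollary}

Two features of the subcritical theory are lost, as the examples of Section~\ref{sec:examples} show. Tangent cones need not be metric cones. Also, a ball that is nearly Euclidean may contain smaller balls that are not, so there is no $\eps$-regularity theorem. The same examples show that the exponent $1-2/n$ in Theorem~\ref{thm:main} is optimal. We do not know whether the loss $\eta$ can be removed.

\subsection{Structure of Article}

Section~\ref{sec:prelim} lists the known results that we use. In Section~\ref{sec:conformal} we construct $\tilde g$ and compare it with $g$. Theorem~\ref{thm:mono} is proved in Section~\ref{sec:volumeformula}. Section~\ref{sec:vol} contains the compactness argument, the rigidity statements and the proofs of the main results. The examples are in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weighted Manifolds}

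Let $(M^n,h)$ carry the measure $m=e^{-F}\vol_h$. Let $L=\Delta-\nabla F\cdot\nabla$, and for $N>n$ let $\Ric_N=\Ric+\Hess F-\frac{dF\otimes dF}{N-n}$. For a ball $Q$, we write $\lambda Q$ for the concentric ball with $\lambda$ times the radius.

\begin{itemize}
\item[(W1)] \emph{Comparison} \cite{WW09}. Let $\mathcal J$ be the density of $m$ in polar coordinates, and $H=\mathcal J'/\mathcal J$. Before the cut locus, $H'\leq-\frac{H^2}{N-1}-\Ric_N(\partial_r,\partial_r)$. If $\Ric_N\geq0$, then $H\leq\frac{N-1}{r}$.

\item[(W2)] \emph{Local analysis} \cite{SC02,BB11}. Suppose that $50Q$ is relatively compact and $\Ric_N\geq0$ on it. Then balls in $10Q$ satisfy the doubling, Poincar\'e and $L^{2N/(N-2)}$ Sobolev inequalities, with constants depending only on $N$. Hence nonnegative subharmonic functions satisfy the mean value inequality, and positive superharmonic functions satisfy the weak Harnack inequality with any exponent below $\frac N{N-2}$. With Bochner's formula this gives $\sup_{\frac12Q}|\nabla u|^2\leq C\fint_Q|\nabla u|^2dm$ whenever $Lu=0$.

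\item[(W3)] \emph{Cutoffs} \cite{CC96}. In the same setting, if $Q$ has radius $s$, there is $\chi\in C_c^\infty(Q,[0,1])$ with $\chi=1$ on $\frac12Q$ and $|\nabla\chi|^2+|L\chi|\leq C(N)s^{-2}$.

\item[(W4)] \emph{Time change} \cite{Stu18,HS22}. If $\Ric_N\geq0$, $\chi>0$ and $N'>N$, then $(\chi^{-2}h,\chi^{-2}m)$ satisfies $\Ric_{N'}\geq\chi L\chi-C(N,N')|\nabla\chi|^2$. If instead we start from an unweighted metric $g$, then $(e^{2w}g,e^{2w}\vol)$ has
\begin{equation}\label{eq:timechange}
\Ric_{N'}=\Ric_g-(\Delta w)g-\frac{(n-2)(N'-2)}{N'-n}\,dw\otimes dw\qquad(N'>n).
\end{equation}
\end{itemize}

\subsection{RCD Spaces}

An $\RCD(0,n)$ space with reference measure $\cH^n$ is called noncollapsed, or $\ncRCD(0,n)$ \cite{DPG18}.

\begin{itemize}
\item[(R1)] A complete weighted manifold with $\Ric_N\geq K$ is $\RCD(K,N)$. This class is compact under pointed measured Gromov--Hausdorff (pmGH) convergence, provided the measure of the unit ball stays bounded above and below \cite{GMS15,EKS15}.

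\item[(R2)] An $\RCD(0,N)$ space is $\RCD(0,N')$ if any two measures with bounded densities and supports are joined by a Wasserstein geodesic along which $U=\exp(-\mathrm{Ent}/N')$ lies above its chord \cite{EKS15}.

\item[(R3)] An $\RCD(0,n)$ space with $\mm\ll\cH^n$ has $\mm=c\cH^n$ for a constant $c$ \cite{BGHZ23}. An $\ncRCD(0,n)$ space has points with tangent cone $\R^n$, and it equals $\R^n$ if $\cH^n(B_r(x))=\omega_nr^n$ for all $r$ \cite{DPG18}.

\item[(R4)] If $\mm(B_r(x))/r^n$ is constant in an $\RCD(0,n)$ space, the space is a metric cone with vertex $x$ \cite{DPG16}. If such a cone is written as $\R^l\times C(Z)$ with $l$ maximal, then all its vertices lie in $\R^l\times\{\text{vertex}\}$ \cite{ABS19}.

\item[(R5)] Under pmGH convergence of $\RCD(K,N)$ spaces, uniformly Lipschitz harmonic functions subconverge, uniformly and strongly in $W^{1,2}$ on smaller balls, to harmonic functions. Every harmonic function on a limit ball arises in this way on smaller balls \cite{AH18}.

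\item[(R6)] If an $\RCD(0,N)$ space with $N<n+1$ carries $n$ harmonic functions with orthonormal gradients, these functions define an isometry onto $\R^n$ \cite{Gig13,ABS19}.
\end{itemize}

\section{The Conformal Metric}\label{sec:conformal}

From now on $(M,g,p)\in\cM(n,A)$. Constants $C,c$ depend only on $n$ and $A$, unless we indicate otherwise.

\subsection{Construction and Oscillation}\label{sec:construction}

Choose a smooth domain $\Omega$ with $B_3(p)\subset\Omega\Subset B_4(p)$. Its boundary is nonempty, since otherwise constant functions would violate \eqref{eq:class}. Choose a smooth $V\geq\Ric_-$ on $\overline\Omega$ with $A\|V\|_{L^{n/2}(\Omega)}\leq2\eps_n$, and put $\mu:=V^{n/2}\vol$. Then $\mu(\Omega)\leq C$.

Let $q\geq\max\{2n,(n-2)(2n-3)\}$ be a dimensional constant, to be fixed shortly. If $q\eps_n$ is small, then $-\Delta-qV$ is coercive by \eqref{eq:class}. So there is a smooth $\varphi\geq1$ with
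\[
-\Delta\varphi=qV\varphi\ \text{ in }\Omega,\qquad\varphi=1\ \text{ on }\partial\Omega .
\]
Put $w:=\frac1q\log\varphi$, $\tilde g:=e^{2w}g$ and $m:=e^{2w}\vol$. A tilde refers to $(\Omega,\tilde g)$. The weighted Laplacian is $e^{-2w}\Delta$, and $|\tn f|^2\,dm=|\nabla f|^2\,d\vol$ for every $f$. Since $-\Delta w=V+q|\nabla w|^2$, formula \eqref{eq:timechange} gives
\begin{equation}\label{eq:curv}
\Ric_{N}\geq0\ \text{ for }N:=n+\tfrac12,\qquad \Ric_{n+\zeta}\geq-\frac{n^2}{\zeta}|\tn w|^2\,\tilde g\ \text{ for }0<\zeta<1 .
\end{equation}

Let $\rho(y):=\td(y,\partial\Omega)$ and $\bar s(y):=10^{-4}\rho(y)$. We call $Q=\tB_s(y)$ \emph{admissible} if $s\leq\rho(y)/100$, and \emph{small} if $s\leq\bar s(y)$. Then (W2) applies to admissible balls. If $Q$ is small, every ball with center in $20Q$ and radius at most $20s$ is admissible. With $p_0:=\frac{4n}{n+6}<\frac n2$, define
\begin{gather*}
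w_Q:=\inf_Qw,\qquad \ell(Q):=se^{-w_Q},\qquad b(Q):=s\Big(\fint_Q|\tn w|^2dm\Big)^{1/2},\\
\beta(Q):=\frac{s}{\inf_Q\varphi}\Big(\fint_Q|\tn\varphi|^2dm\Big)^{1/2},\qquad
a(Q):=\vol(Q)^{2/n}\Big(\fint_QV^{p_0}d\vol\Big)^{1/p_0},
\end{gather*}
and $\gamma:=\beta+a$. We also write $\ell(y,s)$, $\gamma(y,s)$, and so on. The number $\ell(Q)$ will turn out to be the size of $Q$ in the metric $g$. Note that $b\leq\beta$ and $a(Q)\leq\mu(Q)^{2/n}$. The quantities $\theta,b,\beta,a$ do not change when we rescale $g$ or multiply $\varphi$ by a constant.

\begin{lemma}\label{lem:harnack}
If $q\eps_n\leq c(n)$, then every admissible $Q$ satisfies
\[
\Big(\fint_Q\varphi^{12}\,dm\Big)^{1/12}\leq C(n)\inf_Q\varphi,\qquad\beta(Q)\leq C(n).
\]
These constants do not depend on $q$.
\end{lemma}
\begin{proof}
Since $\varphi$ is superharmonic, (W2) bounds its mean on $2Q$ with exponent $\frac{N-1}{N-2}\in(1,2)$ by $C\inf_Q\varphi$. Let $\frac{N-1}{N-2}\leq 2j\leq12$, and test the equation with $\psi^2\varphi^{2j-1}$. By \eqref{eq:class},
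\[
q\int V(\psi\varphi^j)^2d\vol\leq2q\eps_n\int|\nabla(\psi\varphi^j)|^2d\vol,
\]
so the potential term can be absorbed. We obtain
\[
\int|\tn(\psi\varphi^j)|^2dm\leq C(n)\int\varphi^{2j}|\tn\psi|^2dm .
\]
Finitely many steps of Moser's iteration, with the Sobolev inequality of (W2), give the first bound on $\frac32Q$. The case $j=1$ then gives the second.
\end{proof}

By this lemma and doubling, if $Q'\subset Q$ are admissible and $Q'$ has radius at least $s/4$, then $0\leq w_{Q'}-w_Q\leq C(n)/q$. We fix $q$ so large that
\begin{equation}\label{eq:slow}
0\leq w_{Q'}-w_Q\leq10^{-4},
\end{equation}
and then we fix $\eps_n$. The lemma also gives $\fint_Qe^{q(w-w_Q)}dm\leq C$. Since $\vol=e^{-2w}m$, Jensen's inequality yields
\begin{equation}\label{eq:voltheta}
c\,e^{-2w_Q}m(Q)\leq\vol(Q)\leq e^{-2w_Q}m(Q)=\theta(Q)\,\ell(Q)^n .
\end{equation}
Applying \eqref{eq:class} to a cutoff of $Q$ in $2Q$, we find
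\begin{equation}\label{eq:cap}
\vol(Q)^{\frac{n-2}n}\leq Cs^{-2}m(Q),\qquad\text{and hence}\qquad\theta(Q)\geq c .
\end{equation}
We will often use the following consequence of doubling and \eqref{eq:voltheta}: if $Q'\subset Q$ has radius at least $\sigma s$, then $\gamma(Q')\leq C(\sigma)\gamma(Q)$.

\begin{lemma}[Decay]\label{lem:decay}
If $2Q$ is admissible, then
\begin{equation}\label{eq:osc}
\fint_Q(w-w_Q)\,dm\leq C\beta(2Q).
\end{equation}
If $Q$ is admissible and $j\geq0$, then
\begin{equation}\label{eq:decay}
\beta(2^{-j}Q)\leq C2^{-j/2}\beta(Q)+C\sum_{i=0}^j2^{-(j-i)/2}a(2^{-i}Q).
\end{equation}
\end{lemma}
\begin{proof}
Let $\bar\varphi$ be the mean of $\varphi$ on $2Q$. The function $(\bar\varphi-\varphi)_+$ is subharmonic. So the mean value and Poincar\'e inequalities bound both $\bar\varphi-\inf_Q\varphi$ and $\fint_Q|\varphi-\bar\varphi|\,dm$ by $C\beta(2Q)\inf_Q\varphi$. Now \eqref{eq:osc} follows from $\log t\leq t-1$.

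Next let $u$ be harmonic in $Q$ with $\varphi-u\in W^{1,2}_0(Q)$. Put $p_1:=\frac{4n}{n-2}\leq12$, so that $\frac1{p_0}+\frac1{p_1}=\frac{n+2}{2n}$. With norms taken on $Q$ with respect to $\vol$,
\[
\|\nabla(\varphi-u)\|_2^2=q\int_QV\varphi\,(\varphi-u)\,d\vol\leq C\|V\|_{p_0}\|\varphi\|_{p_1}\|\nabla(\varphi-u)\|_2 .
\]
Lemma~\ref{lem:harnack} and \eqref{eq:voltheta} give $\|\varphi\|_{p_1}\leq C\vol(Q)^{1/p_1}\inf_Q\varphi$. Together with \eqref{eq:cap}, this shows
\[
\|\nabla(\varphi-u)\|_2\leq Ca(Q)\vol(Q)^{\frac{n-2}{2n}}\inf_Q\varphi\leq Ca(Q)\,s^{-1}m(Q)^{1/2}\inf_Q\varphi .
\]
By (W2), $\sup_{\frac12Q}|\tn u|^2\leq C\fint_Q|\tn\varphi|^2dm$. Hence $\beta(\sigma Q)\leq C\sigma\beta(Q)+C(\sigma)a(Q)$ for $\sigma\leq\frac12$. Fix a dyadic $\sigma$ with $C\sigma\leq\sigma^{1/2}$, and iterate.
\end{proof}

\subsection{Comparison of Distances}

Since $w\geq w_Q$ on $Q$, curves in $Q$ are never too long for $g$. The danger is a shortcut along a thin set where $w$ is large. The next lemma excludes this.

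\begin{lemma}[No shortcuts]\label{lem:short}
Let $Q$ be small, with radius $s$, and let $\zeta\in(0,1)$. A curve in $\overline Q$ whose endpoints are at $\td$-distance $D$ has $g$-length at least
\[
\exp\big(-w_Q-\zeta-C(\zeta)\gamma(4Q)\big)\,(D-\zeta s).
\]
\end{lemma}
\begin{proof}
For $y\in\overline Q$, let $Q_i:=\tB_{2^{-i}s}(y)$. By \eqref{eq:osc}, $w_{Q_0}-w_{2Q}\leq C\beta(4Q)$ and $w_{Q_{i+1}}-w_{Q_i}\leq C\beta(Q_{i-1})$. We sum these bounds and use \eqref{eq:decay}. For any $I\geq 1$, this gives
\[
w(y)-w_Q\leq C(I)\gamma(4Q)+C\sum_{i>I}\mu(Q_i)^{2/n}.
\]
Let $E$ be the set of $y$ such that $\mu(Q_i)>2^{-i/2}$ for some $i>I$. Outside $E$, the last sum is at most $C2^{-I/n}$. By Vitali's lemma, $E$ is covered by balls of radii $5\cdot2^{-i_\alpha}s$, where $i_\alpha>I$ and $\sum_\alpha2^{-i_\alpha/2}\leq\mu(\Omega)$. The diameters of these balls add up to at most $C2^{-I/2}s$. So the part of the curve outside $E$ has $\tilde g$-length at least $D-C2^{-I/2}s$. Now choose $I$ large in terms of $\zeta$.
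\end{proof}

Taking $\zeta=\frac12$, we see that every small ball $Q$ with center $y$ satisfies
\begin{equation}\label{eq:balls}
B_{c\ell(Q)}(y)\subset Q\subset B_{\ell(Q)}(y).
\end{equation}
The function $s\mapsto\ell(y,s)$ is continuous and strictly increasing. We denote its inverse by $s_y(r)$. By monotonicity of $w_Q$ and \eqref{eq:slow},
\begin{equation}\label{eq:scale}
0.5\,s_y(r)\leq s_y(r/2)\leq0.6\,s_y(r).
\end{equation}

\begin{lemma}\label{lem:top}
If $x\in B_2(p)$, then $\ell(x,\bar s(x))\geq c$.
\end{lemma}
\begin{proof}
Take a shortest $\tilde g$-geodesic from $x$ to $\partial\Omega$. Let $y_i$ be the point on it with $\rho(y_i)=0.999^i\rho(x)$, and let $Q^i$ be the ball about $y_i$ of radius $\rho(y_i)/200$. The ball about $y_{i+1}$ with half the radius of $Q^i$ lies in $Q^i\cap Q^{i+1}$. So $w_{Q^{i+1}}\geq w_{Q^i}-10^{-4}$ by \eqref{eq:slow}. The segment from $y_i$ to $y_{i+1}$ lies in $Q^i$. Therefore
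\[
1\leq d(x,\partial\Omega)\leq\sum_i10^{-3}\rho(y_i)e^{-w_{Q^i}}\leq C\ell(Q^0).
\]
A bounded number of further applications of \eqref{eq:slow} completes the proof.
\end{proof}

\section{Truncated Volume Formula}\label{sec:volumeformula}

Fix a center $x$ and write $\mathcal V(s):=m(\tB_s(x))$. The first inequality in \eqref{eq:curv} gives volume comparison in the wrong dimension $N$. We use the second to recover the dimension $n$, up to an error.

\begin{lemma}\label{lem:riccati}
For $\zeta\in(0,1)$, $\sigma\in[0,1)$ and almost every admissible $s$, with $r=\td(x,\cdot)$,
\begin{equation}\label{eq:riccati}
\frac{s\mathcal V'(s)}{\mathcal V(s)}\leq n+\zeta+N\sigma+\frac{C}{\zeta}\fint_{\tB_s(x)}r^2\min\Big\{\frac sr,\frac1\sigma\Big\}^{N-1}|\tn w|^2\,dm .
\end{equation}
\end{lemma}
\begin{proof}
Put $\kappa:=n^2\zeta^{-1}|\tn w|^2$. By (W1) and \eqref{eq:curv}, $(r^2H)'\leq n+\zeta-1+r^2\kappa$. We integrate from $\sigma r$ to $r$, and use $H\leq(N-1)/r$ at the lower endpoint. This gives
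\[
1+rH(r)\leq n+\zeta+N\sigma+\frac1r\int_{\sigma r}^rt^2\kappa(t)\,dt .
\]
Since $(r\mathcal J)'=(1+rH)\mathcal J$, we have $s\mathcal V'(s)\leq\int_{\tB_s(x)}(1+rH)\,dm$. In the term containing $\kappa$, exchange the integrals in $r$ and $t$, and use $\mathcal J(r)\leq(r/t)^{N-1}\mathcal J(t)$ for $t\leq r\leq\min\{s,t/\sigma\}$.
\end{proof}

A crude choice of the parameters already bounds $\theta$ from above. Let $\alpha:=\frac2{N+1}$.

\begin{lemma}\label{lem:upper}
Every small ball $Q$ of radius $s$ contains a point $y$ with
\begin{equation}\label{eq:bishop}
\theta(y,s)\leq\omega_n\exp\big(Cb(2Q)^\alpha\big).
\end{equation}
Consequently $\theta(Q)\leq C$.
\end{lemma}
\begin{proof}
Taking $\zeta=\sigma=b^\alpha$ in \eqref{eq:riccati} gives $s\mathcal V'/\mathcal V\leq n+Cb^\alpha$. (If $b^\alpha\geq\frac12$, this is immediate from (W1).) As $t\to0$, we have $e^{(n-2)w(y)}m(\tB_t(y))/t^n\to\omega_n$. Since $\inf_{\tB_s(y)}w\leq w(y)$, it follows that
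\[
\theta(y,s)\leq\omega_n\exp\Big(C\int_0^sb(y,t)^\alpha\,\frac{dt}t\Big).
\]
By Fubini's theorem and doubling, $\fint_Qb(y,t)^2dm(y)\leq C(t/s)^2b(2Q)^2$. So the integral in the exponent has mean at most $Cb(2Q)^\alpha$ over $y\in Q$, and \eqref{eq:bishop} follows. Finally, $\theta(Q)\leq C\theta(y,s)$ by doubling and \eqref{eq:slow}.
\end{proof}

By \eqref{eq:voltheta}, \eqref{eq:cap} and Lemma~\ref{lem:upper}, small balls have $\vol(Q)$ comparable to $\ell(Q)^n$. In view of \eqref{eq:balls} and Lemma~\ref{lem:top}, we can fix $r_0(n,A)<\frac18$ such that $s_x(r)\leq\bar s(x)$ and $c\,r^n\leq\vol B_r(x)\leq Cr^n$ for all $x\in B_2(p)$ and $r\leq2r_0$. This is item 1 of Theorem~\ref{thm:main}. Enlarging the radius of a ball about $p$ in steps of $r_0/4$, we also see that $B_{3/2}(p)$ is covered by at most $C$ balls of radius $r_0$.

We now define the error function:
\begin{equation}\label{eq:e}
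e(x,s):=\sum_{i\geq0}2^{-i/4}\gamma(x,2^{-i}s).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
The bounds on $\theta$ are \eqref{eq:cap} and Lemma~\ref{lem:upper}. Let $Q=\tB_s(x)$ be small, and put $Q_i:=2^{-i}Q$. Since $w_{Q_i}\geq w_Q$, these bounds give
\[
m(Q_i)\leq C2^{-in}m(Q),\qquad \vol(Q_i)\leq C2^{-in}\vol(Q).
\]
Apply \eqref{eq:riccati} with $\sigma=0$, and split $Q$ into dyadic annuli. As $N-1-n=-\frac12$, we get
\[
\frac{s\mathcal V'(s)}{\mathcal V(s)}\leq n+\zeta+\frac C\zeta\sum_{i\geq0}2^{-i/2}b(Q_i)^2 .
\]
The sum is bounded, so optimizing in $\zeta$ gives $s\mathcal V'/\mathcal V\leq n+Ce(x,s)$. Since $w_Q$ is nonincreasing in $s$,
\begin{equation}\label{eq:thetamono}
\log\theta(x,s')-\log\theta(x,s)\leq C\int_s^{s'}e(x,t)\,\frac{dt}t\qquad(s\leq s').
\end{equation}
This is \eqref{eq:mono} with $C_*=C+1$.

It remains to sum the errors. Let $v_l$ be the $L^{n/2}$ norm of $V$ on $Q_l\setminus Q_{l+1}$. These annuli are disjoint, so $\sum_lv_l^{n/2}\leq C$. H\"older's inequality on each annulus gives
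\[
a(Q_j)\leq\sum_{l\geq j}v_l\Big(\frac{\vol Q_l}{\vol Q_j}\Big)^{\frac{n-2}{4n}}\leq C\sum_{l\geq j}2^{-\frac{n-2}4(l-j)}v_l .
\]
This bound, \eqref{eq:decay} and \eqref{eq:e} are all convolutions with summable sequences. By Young's inequality, $\sum_je(x,2^{-j}s)^{n/2}\leq C$. Integrating over $s\in[\bar s/2,\bar s]$ gives $\int_0^{\bar s}e^{n/2}\,\frac{dt}t\leq C$. Finally,
\[
\int_{s_0}^se\,\frac{dt}t\leq\Big(\int_0^{\bar s}e^{n/2}\,\frac{dt}t\Big)^{2/n}\Big|\log\frac s{s_0}\Big|^{1-2/n},
\]
which proves \eqref{eq:Wbound}.
\end{proof}

\section{Volume Estimates}\label{sec:vol}

\subsection{Compactness at Scales of Small Error}

We first identify the limits along which $\gamma$ tends to zero. The $L^{n/2}$ norm of $V$ need not tend to zero here, since it may concentrate at smaller scales.

\begin{proposition}\label{prop:compact}
Let $(M_i,g_i,p_i)\in\cM(n,A)$, $x_i\in\Omega_i$ and $s_i>0$. Suppose that $\bar s(x_i)/s_i\to\infty$, and that $\gamma(x_i,Rs_i)\to0$ for every $R\geq1$. Put $r_i:=\ell(x_i,s_i)$. Then a subsequence of $(M_i,r_i^{-1}d,r_i^{-n}\vol,x_i)$ converges in the pmGH sense to an $\ncRCD(0,n)$ space $(X,d,\cH^n,x)$. This space is not a Euclidean half-space, and
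\[
\theta(x_i,Rs_i)\to R^{-n}\cH^n(B_R(x))\qquad\text{for every }R>0 .
\]
\end{proposition}

\begin{proof}
We rescale $g_i$ and multiply $\varphi_i$ by a constant, so that $r_i=s_i=1$. Then $\inf_{\tB_1(x_i)}w_i=0$.

\noindent\textit{1. The two structures have the same limit.}
Fix $R$. By \eqref{eq:osc}, $\inf_{\tB_R(x_i)}w_i\to0$, and $w_i\to0$ in $L^1(\tB_R(x_i),m_i)$. Since $e^{qw_i}$ is bounded in $L^1$ and $q\geq2n$,
\begin{equation}\label{eq:weights}
e^{-2w_i}\to1\quad\text{and}\quad e^{(n-2)w_i}\to1\qquad\text{in }L^1(\tB_R(x_i),m_i).
\end{equation}
In particular, $\vol-m_i\to0$ in total variation on these balls. The lower bound on $w_i$ gives $d\leq\td+o(1)$ there. Lemma~\ref{lem:short}, applied on $\tB_{10R}(x_i)$ with $\zeta$ arbitrarily small, gives $d\geq\td-o(1)$. It also gives $B_R(x_i)\subset\tB_{2R}(x_i)$ for large $i$. So it suffices to study $(\tilde g_i,m_i)$.

These manifolds are incomplete, which we remedy by a device used in \cite{Hoc16}. Take $R_i:=\bar s(x_i)\to\infty$, and let $\chi_i$ be the cutoff of (W3) for $\tB_{R_i}(x_i)$. On the component of $\{\chi_i>0\}$ containing $x_i$, the metric $\chi_i^{-2}\tilde g_i$ is complete. By (W4), $(\chi_i^{-2}\tilde g_i,\chi_i^{-2}m_i)$ has $\Ric_{n+3/4}\geq-CR_i^{-2}$, and nothing has changed on $\tB_{R_i/2}(x_i)$. By (R1), a subsequence converges to an $\RCD(0,n+\frac34)$ space $(X,d,\mm,x)$.

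If $y_i\to y\in X$ and $t>0$, then $\inf_{\tB_t(y_i)}w_i\to0$. Hence $\theta(y_i,t)\to t^{-n}\mm(B_t(y))$. The bounds on $\theta$ show that $\mm$ is Ahlfors $n$-regular.

\noindent\textit{2. The limit is $\RCD(0,n)$.}
Fix $N'=n+\zeta$, and put $\kappa_i:=n^2\zeta^{-1}|\tn w_i|^2$. Then $\kappa_i\to0$ in $L^1$ on balls of fixed radius, because $b\leq\gamma$. Take two probability measures on $X$ with bounded densities and supports. Approximate them by measures on $M_i$ with uniformly bounded densities and supports, and with converging entropies.

By the curvature bound in dimension $n+\frac34$, the Wasserstein geodesic between the approximations also has uniformly bounded densities and supports. Let $E_i(t)$ be the entropy along it. The Jacobian inequality of optimal transport \cite[Chapter 14]{Vil09} and \eqref{eq:curv} give, in the sense of distributions and for some fixed $R$,
\[
E_i''\geq\frac{(E_i')^2}{N'}-C'\int_{\tB_R(x_i)}\kappa_i\,dm_i=\frac{(E_i')^2}{N'}-o(1).
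\]
Here $C'$ is independent of $i$. The functions $U_i=e^{-E_i/N'}$ are uniformly bounded, so $U_i''\leq o(1)$. Since entropy is lower semicontinuous, the chord inequality of (R2) holds along a limit geodesic. Thus $X$ is $\RCD(0,N')$ for every $N'>n$, and hence $\RCD(0,n)$. By (R3), $\mm=c_0\cH^n$ for some $c_0>0$.

\noindent\textit{3. A degree argument.}
This step and the next adapt arguments of \cite{Col97,CC97}. Suppose that $B_4(y)\subset X$ is isometric to $B_4(0)\subset\R^n$, and let $y_i\to y$. By (R5), there are uniformly Lipschitz harmonic maps $u_i:\tB_2(y_i)\to\R^n$ that converge uniformly to the coordinates. Their Gram matrices $G_i=(\langle\tn u_i^a,\tn u_i^b\rangle)$ tend to the identity in $L^1$. For large $i$, the mod $2$ degree of $u_i$ over $B_{3/2}(0)$ is well defined. We claim that it equals $1$.

By the maximal inequality, there are points $z_i\in\tB_1(y_i)$ with
\[
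\sup_{t\leq1/2}\fint_{\tB_t(z_i)}|G_i-I|\,dm_i\to0 .
\]
In particular, $du_i(z_i)$ is invertible. It is therefore enough to show that $z_i$ is the only preimage of $u_i(z_i)$. Suppose that $u_i(z_i')=u_i(z_i)$ with $z_i'\neq z_i$ along a subsequence. Then $t_i:=\td(z_i,z_i')\to0$. Rescale the metric and $u_i-u_i(z_i)$ by $t_i^{-1}$, and normalize the measure. By (R1) and (R5), we obtain an $\RCD(0,n+\frac34)$ space carrying $n$ harmonic functions with orthonormal gradients. These functions take the same values at two points at distance $1$. This contradicts (R6) and proves the claim.

\noindent\textit{4. The constant $c_0$ equals $1$.}
We blow up at a point of $X$ with tangent cone $\R^n$, and pass to a diagonal sequence. The hypotheses are preserved, so we may assume that $X=\R^n$. By Lemma~\ref{lem:upper}, there are $y_i\in\tB_1(x_i)$ with $\theta(y_i,1)\leq\omega_n+o(1)$. Hence $c_0\leq1$.

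On the other hand, the image of $u_i$ contains $B_1(0)$ by Step 3. The Riemannian measure of $\tilde g_i$ is $e^{(n-2)w_i}m_i$. So the area formula and \eqref{eq:weights} give
\[
\omega_n\leq\int_{u_i^{-1}(B_1(0))}\sqrt{\det G_i}\;e^{(n-2)w_i}\,dm_i\longrightarrow c_0\,\omega_n .
\]

\noindent\textit{5. The limit is not a half-space.}
Suppose that it is. Let $y$ be a point at distance $5$ from the boundary, and let $y_i\to y$. Since a half-space is convex, a partition of unity gives continuous maps $F_i$ from the closure of $\tB_{10}(y_i)$ into the half-space that converge uniformly to the identity. The mod $2$ degree of $F_i$ is constant over $B_9(y)\subset\R^n$. It is zero, because this ball contains points outside the half-space. But all preimages of $y$ lie in $\tB_1(y_i)$, and $F_i-y$ is uniformly close to $u_i$ on $\tB_2(y_i)$. By Step 3, the degree is $1$, a contradiction.
\end{proof}

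\subsection{Quantitative Rigidity and Cone Splitting}

We say that $x\in B_2(p)$ is \emph{$\delta$-good at scale $r\leq r_0$} if $s=s_x(r)$ satisfies
\[
s/\delta\leq\bar s(x)\qquad\text{and}\qquad\cW_{s_0,s/\delta}(x)-\cW_{s_0,\delta s}(x)\leq\delta .
\]
The difference does not depend on the choice of $s_0\leq\delta s$.

\begin{lemma}[Almost Rigidity]\label{lem:rigid}
Suppose that $x_i$ is $\delta_i$-good at scale $r_i$ in $(M_i,g_i,p_i)\in\cM(n,A)$, and that $\delta_i\to0$. Then $(M_i,r_i^{-1}d,x_i)$ subconverges to an $\ncRCD(0,n)$ cone with vertex at the base point. This cone is not a half-space.
\end{lemma}
\begin{proof}
Let $s_i=s_{x_i}(r_i)$. By \eqref{eq:mono}, the integral of $e(x_i,t)\,dt/t$ over $[\delta_is_i,s_i/\delta_i]$ tends to zero. Since $\gamma(x_i,t)\leq Ce(x_i,t')$ for $t\leq t'\leq2t$, Proposition~\ref{prop:compact} applies. By the definition of $\cW$, the oscillation of $\log\theta(x_i,\cdot)$ on the same interval also tends to zero. So $R^{-n}\cH^n(B_R(x))$ is constant in the limit, and (R4) concludes the proof.
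\end{proof}

\begin{lemma}[Cone Splitting]\label{lem:split}
There is $C_0(n)$ with the following property. For $\eps,\lambda\in(0,1)$, there is $\delta=\delta(n,A,\eps,\lambda)>0$ such that the following holds. Let $E$ be a set of points that are $\delta$-good at scale $r$. Suppose that $x\in E$ and that $B_r(x)$ is not $(k+1,\eps)$-symmetric. Then $E\cap B_r(x)$ is covered by at most $C_0\lambda^{-k_*}$ balls of radius $\lambda r$ centered in $E$.
\end{lemma}
\begin{proof}
Take counterexamples with $\delta_i\to0$, rescaled so that $r=1$. By Lemma~\ref{lem:rigid}, they subconverge to a cone $\R^l\times C(Z)$, where we take $l$ maximal. Then $l\leq k$. Also $l\neq n-1$, since otherwise the cone would be a half-space. So $l\leq k_*$.

Applying Lemma~\ref{lem:rigid} at points of $E_i\cap B_1(x_i)$, we see that these sets accumulate only at vertices. By (R4), the vertices in the closed unit ball are covered by $C_0(n)\lambda^{-l}$ balls of radius $\lambda/4$. Recentering these balls at points of $E_i$ gives a contradiction for large $i$.
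\end{proof}

\subsection{Proof of Main Theorem}

The covering below is that of \cite{CN13}, in the form given in \cite{BW26} for an unbounded number of bad scales.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Item 1 was proved in Section~\ref{sec:volumeformula}.

\noindent\textit{1. Counting bad scales.}
Fix $x\in B_2(p)$ and $\delta\in(0,1)$, and let $s_j:=s_x(2^{-j}r_0)$. By \eqref{eq:scale}, the intervals $[\delta s_j,s_j/\delta]$ overlap at most $C(\delta)$ times, and at most $C(\delta)$ of them reach beyond $\bar s(x)$. The remaining ones with $j\leq J$ lie in an interval of logarithmic length at most $C(\delta)J$. We truncate $\cW$ at the lower end of this interval. By \eqref{eq:mono} and \eqref{eq:Wbound},
\begin{equation}\label{eq:bad}
\#\{0\leq j\leq J:\ x\text{ is not $\delta$-good at scale }2^{-j}r_0\}\leq C(\delta)J^{1-2/n}.
\end{equation}
By Lemma~\ref{lem:rigid}, a $\delta$-good scale is $(0,\eps)$-symmetric when $\delta=\delta(n,A,\eps)$ is small. This proves item 2.

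\noindent\textit{2. Covering.}
Choose a dyadic $\lambda$ with $C_0\leq\lambda^{-\eta/2}$, let $\delta$ be given by Lemma~\ref{lem:split}, and put $r_j:=\lambda^jr_0$. Fix $J\geq1$. For $x\in\cS^k_{\eps,r_J}$, let $T(x)$ be the set of $j\in\{0,\dots,J-1\}$ such that $x$ is not $\delta$-good at scale $r_j$. By \eqref{eq:bad}, $\#T(x)\leq K_J:=C'J^{1-2/n}$, where $C'=C'(n,A,\eps,\eta)$. So at most $(J+1)^{K_J}$ sets $T$ occur.

Fix one such $T$, and let $E:=\{x\in\cS^k_{\eps,r_J}:T(x)=T\}$. We start with at most $C$ balls of radius $r_0$ that are centered in $E$ and cover it. We then refine this covering from radius $r_j$ to radius $r_{j+1}$, keeping the centers in $E$. If $j\notin T$, Lemma~\ref{lem:split} replaces each ball by at most $\lambda^{-k_*-\eta/2}$ balls. If $j\in T$, item 1 replaces it by at most $C\lambda^{-n}$ balls. Altogether, $\cS^k_{\eps,r_J}$ is covered by at most
\begin{equation}\label{eq:cover}
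C\big((J+1)C\lambda^{-n}\big)^{K_J}\lambda^{-J(k_*+\eta/2)}\leq C(n,A,\eps,\eta)\,r_J^{-k_*-\eta}
\end{equation}
balls of radius $r_J$. The last inequality holds because $K_J\log(J+1)=o(J)$.

For $r_{J+1}<r\leq r_J$ we have $\cS^k_{\eps,r}\subset\cS^k_{\eps,r_J}$, so item 3 follows from \eqref{eq:cover} and item 1. For $r>r_1$, it follows from $\vol B_1(p)\leq C$.
\end{proof}

\subsection{Limit Spaces}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Fix $x\in B_1(p)$ and $x_i\to x$, and write $s_i(r):=s_{x_i}(r)$.

\noindent\textit{1. Tangent cones.}
The sequences $\big(\gamma(x_i,s_i(2^{-j}r_0))\big)_j$ are bounded in $\ell^{n/2}$, by Theorem~\ref{thm:mono} and \eqref{eq:scale}. After passing to a subsequence in $i$, they converge termwise to a sequence in $\ell^{n/2}$. Hence
\[
\lim_{r\to0}\limsup_{i\to\infty}\gamma(x_i,Rs_i(r))=0\qquad\text{for every }R\geq1.
\]
By a diagonal argument, Proposition~\ref{prop:compact} applies to every tangent cone at $x$. So each one is an $\ncRCD(0,n)$ space, on which the rescalings $r^{-n}\mm$ converge to $\cH^n$. The same proposition gives
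\begin{equation}\label{eq:density}
\lim_{r\to0}\limsup_{i\to\infty}\big|\theta(x_i,s_i(r))-r^{-n}\mm(B_r(x))\big|=0 .
\end{equation}
By \eqref{eq:bad} and the pigeonhole principle, for each $\delta$ there are arbitrarily small scales at which infinitely many $x_i$ are $\delta$-good. Lemma~\ref{lem:rigid} then produces a tangent cone that is a metric cone. This proves item 2.

\noindent\textit{2. The exceptional set.}
We may assume that the measures $\mu_i=V_i^{n/2}\vol$ converge to a finite measure $\mu_\infty$. Let $Y$ be the set of points $x$ such that, for every $t>0$, we have $\mu_\infty(B_r(x))>r^t$ for arbitrarily small $r$. By Vitali's lemma, $\cH^t(Y)<\infty$ for every $t>0$. So $\dim_\cH Y=0$.

Let $x\notin Y$. By \eqref{eq:balls}, \eqref{eq:decay} and $a\leq\mu^{2/n}$, there are $C_x,c_x>0$ such that
\[
\limsup_{i\to\infty}e(x_i,2^{-j}s_i(r_0))\leq C_x2^{-c_xj}\qquad\text{for all }j\geq0.
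\]
The errors in \eqref{eq:thetamono} are therefore summable in the limit. With \eqref{eq:density}, this gives
\[
\limsup_{r\to0}r^{-n}\mm(B_r(x))\leq\liminf_{r\to0}r^{-n}\mm(B_r(x)).
\]
So the density at $x$ exists, and every tangent cone has constant volume ratio equal to it. Item 3 follows from (R4).

\noindent\textit{3. Dimension bounds.}
Let $x\in\cS^k$. We claim that, for some $\eps>0$, no ball $B_t(x)$ with $t\leq r_0$ is $(k+1,\eps)$-symmetric. Otherwise a ball about $x$, or the unit ball of a tangent cone at $x$, would be isometric to a ball about the vertex of some $\R^{k+1}\times C(Z)$. A further blow-up would give a tangent cone at $x$ that splits off $\R^{k+1}$.

For each fixed $r$, it follows that $x$ is a limit of points in the strata $\cS^k_{\eps/2,r}$ of $M_i$. So \eqref{eq:cover} passes to the limit. Letting $\eps$ and $\eta$ tend to zero, we get $\dim_\cH\cS^k\leq k_*$.

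If $x\notin\cS^{n-1}\cup Y$, then one tangent cone at $x$ is $\R^n$, and the density at $x$ is $\omega_n$. By (R3), all tangent cones at $x$ are $\R^n$. Thus $\cS\subset\cS^{n-1}\cup Y$, which proves item 4.

\noindent\textit{4. The measure.}
Since $\mm$ is Ahlfors regular, $\mm$ and $\cH^n$ are mutually absolutely continuous, and $\cS$ is negligible for both. At $x\notin\cS$, the rescalings of $(X,\mm)$ converge to $\R^n$ with Lebesgue measure. So $\mm(B_r(x))/(\omega_nr^n)\to1$, and Vitali's theorem gives $\cH^n\leq\mm$. The Euclidean isodiametric inequality shows that closed sets $E\ni x$ satisfy $\mm(E)\leq(1+o(1))\,\omega_n(\operatorname{diam}E/2)^n$ as $\operatorname{diam}E\to0$. Hence $\mm\leq\cH^n$ by \cite[2.10.17]{Fed69}. This proves item 1.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
The Sobolev inequality gives $\vol B_r\geq c\,r^n$ for $r\leq1$; see \cite{SC02}. Since the total volume is bounded, a subsequence converges. We may assume that the measures $(1+\Ric_-^{\,n/2})\vol$ converge to a measure $\nu$.

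Let $\tau:=\min\{\eps_n,1\}^{n/2}(2A)^{-n/2}$. At most $\Lambda/\tau$ points have $\nu(\{x\})\geq\tau$. At any other point $x$, we have $\nu(B_{5t}(x))<\tau$ for some $t>0$. Let $x_i\to x$. For large $i$ and $\psi\in C_c^\infty(B_{4t}(x_i))$, H\"older's inequality gives $A\int\psi^2\leq\frac12\|\psi\|_{L^{2n/(n-2)}}^2$. Hence $(M_i,t^{-2}g_i,x_i)\in\cM(n,2A)$, and Theorem~\ref{thm:limit} applies near $x$.
\end{proof}

\section{Examples}\label{sec:examples}

On $\R^n$, consider
\[
g=dr^2+f(r)^2g_{S^{n-1}},\qquad f(r)=\int_0^rh(\log t)\,dt,
\]
where $h:\R\to[\frac12,1]$ is smooth and equals $1$ outside a compact set. This metric is $2$-bi-Lipschitz to the Euclidean one, so its Sobolev constant is at most $A(n)$. Its Ricci eigenvalues are $-(n-1)f''/f$ and $-f''/f+(n-2)(1-f'^2)/f^2$. Therefore
\[
\int\Ric_-^{\,n/2}\,d\vol\leq C(n)\int_\R(h')_+^{n/2}.
\]

By a \emph{tooth of length $L$} we mean an interval on which $h$ first drops from $1$ to $\frac12$, with a fixed profile of unit length, and then returns to $1$ over a length $L$, with slope at most $1/L$. A tooth contributes at most $CL^{1-n/2}$ to the last integral.

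Consider a drop that follows a long tooth. At the corresponding scale, the metric is close to a fixed smooth metric that is flat near the origin but is not flat. A suitable ball about the origin in this metric is not a ball in a cone with vertex there. So each such drop gives a dyadic scale that is not $(0,\eps(n))$-symmetric.

\noindent\textit{Optimality of the rate.}
Place $K$ consecutive teeth of length $L$ just below $\log r_0$, where $K$ is the integer part of $cL^{n/2-1}$. For small $c$, the manifold belongs to $\cM(n,A)$. The teeth occupy $J\approx L^{n/2}$ dyadic scales, and $K\approx J^{1-2/n}$. Thus item 2 of Theorem~\ref{thm:main} cannot be improved.

\noindent\textit{Tangent cones that are not cones.}
Choose $L_j\to\infty$ with $\sum_jL_j^{1-n/2}$ as small as we like. Let $g_i$ have teeth of lengths $L_1,\dots,L_i$, placed consecutively downward from $\log r_1$, for some small $r_1>0$. These metrics lie in $\cM(n,A)$. Their limit has a tangent cone at the origin that is not a metric cone. So the exceptional set in Theorem~\ref{thm:limit} can be nonempty.

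Finally, $r-r_1\leq f(r)\leq r$ in this example. The unit ball is therefore arbitrarily close to the Euclidean one when $r_1$ is small, while some smaller balls about the origin stay a definite distance from every cone. Hence no $\eps$-regularity theorem holds in $\cM(n,A)$, however small $\|\Ric_-\|_{L^{n/2}}$ is.

\begingroup
\small
\setlength{\parskip}{0pt}
\endgroup

\end{document}
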